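\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defin}[theorem]{Definition}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Eb}{\overline{\mathbb{E}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hx}{\widehat{x}}
\newcommand{\hw}{\widehat{w}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
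\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Markov-modulated random recurrence equations\\ and the Refael--Moore law for random spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the mean entanglement entropy of $L$ consecutive spins in the ground state of the random XX chain is $\frac{\log 2}{3}\log L+O(1)$, and that it is $\frac{\log 2}{6}\log L+O(1)$ for the critical random transverse-field Ising chain. These laws were predicted by Refael and Moore in 2004. They hold at every disorder strength, for independent or Markov-modulated couplings with three logarithmic moments, and for all finite R\'enyi indices $\alpha\geq 1/2$. Moreover, we show that the entropy is self-averaging, and that the entanglement spectrum is that of a collection of singlets up to an error with bounded mean. The proof expresses the entanglement across a bond through the stationary solution of a Markov-modulated random recurrence equation. We determine the joint law of this solution and its modulator at small energies and read off the constant.
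\end{abstract}

2020 {\sl Mathematics subject classification.} 82B44, 60H25 (primary), 81P42, 47B80, 60K37 (secondary)

\medskip
{\sl Keywords:} entanglement entropy; exponential functional; Markov additive process; Markov-modulated random recurrence equation; random singlet phase; transverse-field Ising chain; XX chain

\section{Introduction}\label{S1}

Given positive couplings $(t_n)_{n\in\ZZ}$, the \emph{XX chain} and the \emph{transverse-field Ising chain} are the quantum spin systems with Hamiltonians
\begin{equation}\label{eq-ham}
H^{\rm XX}=\frac12\sum_n t_n\big(\sigma^x_n\sigma^x_{n+1}+\sigma^y_n\sigma^y_{n+1}\big),\qquad
H^{\rm Is}=-\sum_n\big(t_{2n-1}\sigma^z_n+t_{2n}\sigma^x_n\sigma^x_{n+1}\big).
\end{equation}
Let $\varrho_L$ be the restriction of the ground state to the spins $1,\dots,L$. Its \emph{entanglement entropy} of index $\alpha$ is $(1-\alpha)^{-1}\log\Tr\varrho_L^\alpha$, which for $\alpha=1$ is read as $-\Tr\varrho_L\log\varrho_L$. We denote it by $S_\alpha(L)$ for the XX chain and by $S^{\rm Is}_\alpha(L)$ for the Ising chain. All logarithms are natural.

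For constant couplings, $S_1(L)$ and $S^{\rm Is}_1(L)$ grow like $\frac13\log L$ and $\frac16\log L$, cf.\ \cite{VLRK} and \cite{JK}. For random couplings, the renormalization analysis of Fisher \cite{F94,F95} suggests a very different ground state, made of singlets of all lengths. By counting these singlets, Refael and Moore \cite{RM} predicted that at criticality
\begin{equation}\label{eq-RM}
\EE S_1(L)=\frac{\log2}{3}\log L+O(1),\qquad \EE S_1^{\rm Is}(L)=\frac{\log2}{6}\log L+O(1),
\end{equation}
whatever the distribution of the disorder. In physical terms, any amount of randomness multiplies the central charge by $\log 2$. The prediction has been tested numerically and extended in several directions, see e.g.\ \cite{La}, \cite{HVLM} or \cite{FCM}.

The mathematical literature on entanglement in disordered chains mostly concerns systems that are localized at the Fermi energy, where the entropy stays bounded, see \cite{AS} and \cite{EPS}. The result closest to \eqref{eq-RM} is due to M\"uller, Pastur and Schulte \cite{MPS}, who obtain a logarithmic lower bound for a different system, the weakly disordered random dimer model. At the critical point of \eqref{eq-ham}, rigorous results are available for the density of states \cite{KV} and for the associated Lyapunov exponent \cite{GG,CGGH,DSS}. Fisher's picture has also been confirmed for classical relatives of these chains, namely Sinai's walk \cite{BF} and the random field Ising chain \cite{CGH}. However, we know of no proof of \eqref{eq-RM}, nor of the weaker statement that these entropies are of logarithmic order.

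The aim of this paper is to prove \eqref{eq-RM}. This is done in Theorem \ref{thm-main}, which also covers Markov-modulated couplings and R\'enyi entropies, and which shows that a typical sample has the same leading asymptotics as the mean.

Our starting point is an idea from Behme and Sideris \cite{BS}. They pass from Markov-modulated random recurrence equations to processes driven by Markov additive processes, describe the stationary solution as an exponential functional of the time-reversed driver, and relate such functionals to ruin probabilities; see also \cite{AB} for discrete time. In Section \ref{S2} we show that the entanglement across a bond is governed by two solutions of such an equation, one for each side of the bond. The modulator is the Riccati chain of the half-line, a softly reflected random walk of the type introduced by Derrida and Hilhorst \cite{DH}. Its state space is uncountable, so the theorems of \cite{BS} do not apply and we prove what we need directly.

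In Section \ref{S3} we determine the joint stationary law of the solution and its modulator at energy $e^{-\Gamma}$, for large $\Gamma$. The modulator is almost uniform on $[-\Gamma,\Gamma]$, and the solution is almost a Bernoulli variable whose parameter is a gambler's ruin probability. In Section \ref{S4} we insert this law into a computation of Kac--Rice type and obtain \eqref{eq-RM}. No renormalization procedure is used.

\section{A representation of the entanglement across a bond}\label{S2}

We introduce the model in Section \ref{S2a}, derive the recurrence equation in Section \ref{S2b}, and connect the two in Section \ref{S2c}. Throughout, $c$ and $C$ are positive constants that depend only on the law of the couplings and their modulator, and may change from line to line. The trace norm and the Hilbert--Schmidt norm are $\|\cdot\|_1$ and $\|\cdot\|_2$.

\subsection{Some preliminaries on the couplings and on free fermions}\label{S2a}

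\begin{defin}\label{def-crit}
Let $(t_n)_{n\in\ZZ}$ be strictly positive random variables and set $z_n:=2(-1)^n\log t_n$. We call $(t_n)$ a \emph{critical Markov-modulated sequence} if the following holds.
\begin{itemize}
\item[(C1)] There is an irreducible Markov chain $(J_n)_{n\in\ZZ}$ of period two on a finite set $\cS$, with cyclic classes $\cS_0,\cS_1$, such that $J_n\in\cS_{n\bmod 2}$ and the law of $J$ is invariant under $n\mapsto n+2$. Given $J$, the $t_n$ are independent, and the law of $t_n$ depends only on $J_n$.
\item[(C2)] $\EE|z_0|^3+\EE|z_1|^3<\infty$ and $\EE[z_0+z_1]=0$.
\item[(C3)] $\sigma^2:=\lim_{n\to\infty}n^{-1}\Var(z_1+\dots+z_n)>0$.
\end{itemize}
\end{defin}

\begin{ex}
The period in (C1) only records the parity of $n$. With $J_n=n\bmod2$ the definition covers all non-constant i.i.d.\ couplings with $\EE|\log t_0|^3<\infty$, for instance two-valued ones or ones that are uniform on $(0,1)$. It also covers the Ising chain with independent i.i.d.\ fields and bonds that have three logarithmic moments and are not both constant, at its critical point $\EE\log t_0=\EE\log t_1$. A stationary, irreducible and aperiodic modulator is brought into the form (C1) by appending the parity to its state.
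\end{ex}

From now on we assume (C1)--(C3). These conditions are preserved when $(t_n)$ is replaced by $(t_{n+1})$ or by $(t_{-n})$.

Define the Jacobi operator $h$ on $\ell^2(\ZZ)$ by
$$(h\phi)(n)=t_{n-1}\phi(n-1)+t_n\phi(n+1).$$
Almost surely $\sum 1/t_n$ diverges in both directions. By Carleman's criterion, $h$ and its restrictions to half-lines are therefore essentially self-adjoint on the finitely supported vectors. Moreover $\ker h=\{0\}$ a.s. Indeed, a non-zero square summable solution of $h\phi=0$ would force one of the sums $z_1+\dots+z_{2n}$ and $z_2+\dots+z_{2n+1}$ to tend to $+\infty$ or to $-\infty$. By ergodicity and the central limit theorem this has probability zero. Hence $\Sigma:=\sgn(h)$ satisfies $\Sigma^2=1$.

We use the standard free fermion description of \eqref{eq-ham}, see \cite{LSM,VLRK,Pe,IJ}. Let $h^{(N)}$ be the restriction of $h$ to $\{-2N+1,\dots,2N\}$, which is invertible. The open XX chain on these sites has a unique ground state, and the entropy of $I_L:=\{1,\dots,L\}$ in this state is
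\begin{equation}\label{eq-ff}
S_\alpha(L)=\sum_{k=1}^L H_\alpha\Big(\frac{1+\nu_k}{2}\Big),\qquad H_\alpha(p):=\frac{\log(p^\alpha+(1-p)^\alpha)}{1-\alpha}.
\end{equation}
Here $\nu_1,\dots,\nu_L$ are the eigenvalues of the compression of $\sgn(h^{(N)})$ to $I_L$, and $H_1$ is the binary entropy. For the open Ising chain on $\{-N+1,\dots,N\}$ one has
\begin{equation}\label{eq-Is}
S_\alpha^{\rm Is}(L)=\tfrac12S_\alpha(2L).
\end{equation}
As $N\to\infty$, we have $h^{(N)}\to h$ in the strong resolvent sense. Since $\ker h=\{0\}$, it follows that $\sgn(h^{(N)})\to\Sigma$ strongly. The entropies of the infinite chains are the corresponding limits, so they are given by \eqref{eq-ff} and \eqref{eq-Is} with $\Sigma$ in place of $\sgn(h^{(N)})$.

Let $s_1,\dots,s_L\in[0,1]$ be the singular values of
$$X_L:=\one_{\ZZ\setminus I_L}\,\Sigma\,\one_{I_L}.$$

\begin{lem}\label{lem-ent}
For every $\alpha\in[\frac12,\infty)$ there is a constant $C_\alpha$ such that
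$$\big|S_\alpha(L)-\|X_L\|_2^2\log2\big|\leq C_\alpha\sum_{k}s_k(1-s_k)=C_\alpha\big(\|X_L\|_1-\|X_L\|_2^2\big).$$
\end{lem}

\begin{proof}
As $\Sigma^2=1$, we may number the singular values so that $\nu_k^2+s_k^2=1$. Let $\nu^2+s^2=1$. Then $H_\alpha(\frac{1+\nu}2)=\log2-O(\nu^2)=\log 2-O(1-s)$. Also $0\leq H_\alpha(\frac{1+\nu}2)\leq H_{1/2}(\frac{1+\nu}2)=\log(1+s)\leq s$. Using the first estimate for $s\geq\frac12$ and the second for $s<\frac12$ gives $|H_\alpha(\frac{1+\nu}2)-s^2\log2|\leq C_\alpha s(1-s)$.
\end{proof}

\subsection{From Weyl solutions to a Markov-modulated random recurrence equation}\label{S2b}

Let $\Gamma\in\RR$ and $\eta:=e^{-\Gamma}$. Write $h_n$ for the restriction of $h$ to $\{n,n+1,\dots\}$ and set
$$\phi_n:=(h_n-i\eta)^{-1}\delta_n,\qquad \psi_n:=\phi_n/\|\phi_n\|.$$
Conjugation by the signs $(-1)^k$ turns $h_n$ into $-h_n$, so the spectral measure of $\delta_n$ is symmetric. Therefore
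$$\phi_n(n)=iM_n,\qquad 0<M_n\leq 1/\eta,\qquad \|\phi_n\|^2=M_n/\eta.$$
We define the weights of the two sublattices by
$$P_n:=\sum_{k\ \rm odd}|\psi_n(k)|^2,\qquad Q_n:=1-P_n.$$
With $e_n:=(-1)^{n+1}$ and $u(x):=\log(1+e^x)$ we further set
$$x_n:=e_n\log M_n,\quad w_n:=x_{n+1}+z_n,\quad d_n:=e_nw_n-\Gamma,\quad \ell_n:=u(d_n),\quad A_n:=e^{-\ell_n}.$$
All these quantities depend on $\Gamma$, and a prime on them denotes the derivative in $\Gamma$.

\begin{lem}\label{lem-rre}
\begin{itemize}
\item[a)] We have $1-A_n=\eta M_n$ and
\begin{align}
x_n&=x_{n+1}+z_n-e_n\ell_n,\label{eq-ric}\\
P_n&=A_nP_{n+1}+(1-A_n)\one_{\{n\ \rm odd\}}.\label{eq-rre}
\end{align}
Moreover $e_nx_n<\Gamma$, and $|x_n|\leq\Gamma+|z_n|+1$ if $\Gamma\geq0$.
\item[b)] With $\xi_n:=\ell_1+\dots+\ell_n$ we have $\sum_{k>n}|\psi_1(k)|^2=e^{-\xi_n}$ and
\begin{equation}\label{eq-expf}
P_1=\sum_{n\geq1,\ n\ \rm odd}e^{-\xi_{n-1}}(1-A_n).
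\end{equation}
\item[c)] $x_1'=2P_1-1$, $\ \|\psi_1'\|^2=P_1Q_1$ and $|P_1'|\leq2P_1Q_1$.
\end{itemize}
\end{lem}

\begin{proof}
The restriction of $\phi_n$ to $\{n+1,n+2,\dots\}$ equals $-it_nM_n\phi_{n+1}$. The equation for $\phi_n$ at the site $n$ then reads
\begin{equation}\label{eq-M}
M_n=(\eta+t_n^2M_{n+1})^{-1}.
\end{equation}
Since $t_n^2M_{n+1}=e^{-e_nw_n}$, this gives \eqref{eq-ric} and $\eta M_n=1-A_n$. For $\eta\leq1$ and $M_{n+1}\leq1/\eta$ it also gives $\eta/(1+t_n^2)\leq M_n<1/\eta$, and hence the bounds on $x_n$. Next, $|\psi_n(n)|^2=\eta M_n=1-A_n$, and the remaining part of $\psi_n$ is a multiple of $\psi_{n+1}$. This proves \eqref{eq-rre} and b). It also shows that $\psi_1$ is imaginary on odd sites and real on even sites.

For c) we pass to the spectral representation of $h_1$, where $\phi_1$ is the function $(E-i\eta)^{-1}$. Then $\phi_1'=\zeta\phi_1$ with
$$\zeta(E)=\frac{-i\eta}{E-i\eta},\qquad \chi:=\re\zeta=|\zeta|^2=\frac{\eta^2}{E^2+\eta^2}.$$
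Let $\langle\cdot\rangle$ be the mean under the spectral measure of $\psi_1$. The entrywise imaginary part of $\phi_1$ is $\eta(h_1^2+\eta^2)^{-1}\delta_1$, so $P_1=\langle\chi\rangle$. Thus $(\log\|\phi_1\|)'=P_1$. This yields $x_1'=2P_1-1$ and $\psi_1'=(\zeta-P_1)\psi_1$, whence $\|\psi_1'\|^2=P_1-P_1^2$. Finally $\chi'=-2\chi(1-\chi)$, so that
$$P_1'=2\langle(\chi-P_1)^2\rangle-2\langle\chi(1-\chi)\rangle.$$
The two means on the right are non-negative and add up to $P_1Q_1$.
\end{proof}

\begin{remark}
As $n$ decreases, $(x_n,J_n)$ is a Markov chain. Its first component is a centred walk that is pushed down near $\Gamma$ at odd times and up near $-\Gamma$ at even times. The coefficients of \eqref{eq-rre} are functions of this chain, so \eqref{eq-rre} is a Markov-modulated random recurrence equation. Formula \eqref{eq-expf} writes its stationary solution as an exponential functional of the time-reversed Markov additive process, in analogy to \cite[Thm.~3.3]{BS}.
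\end{remark}

\subsection{An integral representation}\label{S2c}

We now cut the bond between the sites $0$ and $1$. Put $(x_+,p_+,q_+,\psi_+):=(x_1,P_1,Q_1,\psi_1)$. Let $(x_-,p_-,q_-,\psi_-)$ be the same objects for the reflected sequence $(t_{-n})$, where $\psi_-$ is moved to the sites $n\leq0$ by the map $n\mapsto1-n$. Define
\begin{gather*}
a:=x_++x_-+2\log t_0,\qquad r:=p_++p_--1,\qquad \omega:=\sqrt{p_+q_+}+\sqrt{p_-q_-},\\
K:=-\re(\psi_-\psi_+^{\mathsf T})=\im\psi_-(\im\psi_+)^{\mathsf T}-\re\psi_-(\re\psi_+)^{\mathsf T},\qquad F(x):=\frac1{\pi\cosh(x/2)},
\end{gather*}
with real and imaginary parts taken entrywise. Note that $\int_\RR F=2$ and
\begin{equation}\label{eq-r2}
r^2=p_+p_-+q_+q_--p_+q_+-p_-q_-.
\end{equation}

\begin{Prop}\label{prop-rep}
\begin{itemize}
\item[a)] The operators $\int_{\Gamma_1}^{\Gamma_2}F(a)K\,d\Gamma$ have norm at most one. They converge strongly to $\one_{\{n\leq0\}}\Sigma\one_{\{n\geq1\}}$ as $\Gamma_1\to-\infty$ and $\Gamma_2\to\infty$.
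\item[b)] For all $\Gamma_1,\Gamma_2$ the Hilbert--Schmidt product $\langle K(\Gamma_1),K(\Gamma_2)\rangle$ is non-negative. Further,
$$r^2\leq\|K\|_2^2\leq\|K\|_1\leq\min\{1,r^2+3\omega\},\qquad\|K'\|_1\leq\omega.$$
\item[c)] $a'=2r$ and $|r'|\leq2(p_+q_++p_-q_-)\leq\omega$. The distance of $r$ from $\{-1,0,1\}$ is at most $\omega$.
\end{itemize}
\end{Prop}

\begin{proof}
a) Let $\phi_\pm$ be the unnormalized versions of $\psi_\pm$, so that $\|\phi_\pm\|^2=e^{x_\pm}/\eta$. The resolvent identity for the removal of the bond $t_0$ gives
$$\one_{\{n\leq0\}}(h-i\eta)^{-1}\one_{\{n\geq1\}}=-\frac{t_0\,\phi_-\phi_+^{\mathsf T}}{1+t_0^2e^{x_++x_-}}=-\frac{\psi_-\psi_+^{\mathsf T}}{2\eta\cosh(a/2)}.$$
Taking real parts and integrating, we find
$$\int_{\Gamma_1}^{\Gamma_2}F(a)K\,d\Gamma=\one_{\{n\leq0\}}\bigg(\frac2\pi\int_{e^{-\Gamma_2}}^{e^{-\Gamma_1}}\frac{h}{h^2+\eta^2}\,d\eta\bigg)\one_{\{n\geq1\}}.$$
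The function of $h$ in brackets is bounded by one and converges pointwise to $\sgn$.

b) The real and imaginary parts of $\psi_\pm$ live on different sublattices. Hence $K$ has the singular values $\sqrt{p_+p_-}$ and $\sqrt{q_+q_-}$. The norm bounds follow from \eqref{eq-r2} and $\sqrt p-p\leq\sqrt{p(1-p)}$. The bound on $K'$ follows from Lemma \ref{lem-rre} c). In the product $\langle K(\Gamma_1),K(\Gamma_2)\rangle$ the mixed terms vanish. The factors in the two remaining terms are positive multiples of the integrals of $\eta_1\eta_2/D(E)$ and $E^2/D(E)$ against spectral measures, where $D(E)=(E^2+\eta_1^2)(E^2+\eta_2^2)$. They are therefore non-negative.

c) This follows from Lemma \ref{lem-rre} c) and $\min\{p,1-p\}\leq\sqrt{p(1-p)}\leq\frac12$.
\end{proof}

\section{The stationary solution at small energies}\label{S3}

In this section $\Gamma\geq\Gamma_0$, where $\Gamma_0$ is a sufficiently large constant, which we take to be a power of two. We study the law of $(x_n,P_n)$ by inserting test functions into the identity that expresses its stationarity. This device is familiar from steady-state diffusion approximations, see e.g.\ \cite{BD}, and the correctors below are the usual ones of averaging theory. For independent disorder and the modulator alone, related estimates can be found in \cite{GG,CGGH,DSS}.

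\subsection{Further preliminaries on the time-reversed chain}

Let $\cG_n:=\sigma(J_k,t_k:k\geq n)$, so that $x_n$ and $P_n$ are $\cG_n$-measurable. The conditional law of $(J_k,t_k)_{k<n}$ given $\cG_n$ depends only on $J_n$. As $\cS$ is finite, it is at most a constant times the unconditional law. For a sequence $(U_n)$ whose means have period two we write $\Eb[U_n]:=\frac12(\EE U_0+\EE U_1)$.

By irreducibility and (C2) there is a function $g:\cS\to\RR$ such that
$$D_n:=z_n+g(J_n)-g(J_{n+1})\quad\text{satisfies}\quad\EE[D_n|\cG_{n+1}]=0.$$
Then $\Eb[D_n^2]=\sigma^2$. Hence there is also a function $\widetilde g:\cS\to\RR$ with
$$\EE\big[\tfrac12D_n^2+\widetilde g(J_n)-\widetilde g(J_{n+1})\,\big|\,\cG_{n+1}\big]=\tfrac12\sigma^2.$$
We put $\hx_n:=x_n+g(J_n)$ and $\hw_n:=w_n+g(J_n)$, so that
$$\hw_n=\hx_{n+1}+D_n,\qquad\hx_n=\hw_n-e_n\ell_n.$$
For a function $\Phi$ on $\RR\times\cS$ of at most quadratic growth let
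$$\cA\Phi(x,j):=\EE[\Phi(x+D_n,J_n)|J_{n+1}=j]-\Phi(x,j).$$
Let $Y_n$ be a bounded function of $P_n$. The mean of $Y_n\Phi(\hx_n,J_n)$ has period two, and this gives the \emph{balance equation}
\begin{equation}\label{eq-bal}
\Eb\big[Y_n\,\cA\Phi(\hx_n,J_n)\big]=\Eb\big[Y_{n+1}\Phi(\hw_n,J_n)-Y_n\Phi(\hx_n,J_n)\big].
\end{equation}
Finally we set
$$\Delta_n:=e_n(P_n-P_{n+1})=(1-A_n)\,|\one_{\{n\ \rm odd\}}-P_{n+1}|$$
and record the elementary bounds
\begin{equation}\label{eq-elem}
A_n\ell_n\leq1-A_n,\qquad\ell_n\leq2(1-A_n)(1+|d_n|),\qquad|\hx_n-e_n\Gamma|,\ |\hw_n-e_n\Gamma|\leq C+|d_n|.
\end{equation}

\subsection{Estimates at the barriers}

\begin{lem}\label{lem-bar}
For all $n\in\ZZ$ and $y\in\RR$ the following holds.
\begin{itemize}
\item[a)] $\PP(|x_n-y|\leq1)\leq C/\Gamma$ and $\PP(|x_n|\geq\Gamma)\leq C/\Gamma$.
\item[b)] $\EE[(1-A_n)(1+|d_n|)^2]\leq C/\Gamma$ and $\EE\ell_n=\sigma^2/(2\Gamma)+O(\Gamma^{-2})$.
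\item[c)] $\EE[\Delta_n(1+|d_n|)]\leq C/\Gamma^2$.
\end{itemize}
\end{lem}

\begin{proof}
Shifting the couplings by one site replaces $(x,P)$ by $(-x,Q)$. It therefore suffices to prove each claim for $n=1$.

a) Equation \eqref{eq-bal} with $Y=1$ and $\Phi(x)=x$ shows that $\EE\ell_0=\EE\ell_1$. With $\Phi(x)=x^2$ it gives
\begin{equation}\label{eq-quad}
\sigma^2=\Eb\big[\ell_n\big(2\Gamma+2d_n-\ell_n+2e_ng(J_n)\big)\big].
\end{equation}
Since $2d_n-\ell_n\geq-2d_n^--1$ and $\ell_nd_n^-\leq1$, we obtain $\EE\ell_n\leq C/\Gamma$. On $\{x_1\leq-\Gamma\}$ we have $\ell_0\geq u(-z_0)$, and $\EE[u(-z_0)|\cG_1]\geq c$. As $x_1<\Gamma$, it follows that $\PP(|x_1|\geq\Gamma)\leq C/\Gamma$.

The function $u$ is strictly convex, so $\kappa:=\cA u\geq0$. By (C3) there is a state $j_0$ for which the continuous function $\kappa(\cdot,j_0)$ is strictly positive. We claim that for $Y_n=1$ and for $Y_n=Q_n$
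\begin{equation}\label{eq-comp}
\EE\big[Y_1;\,|x_1-y|\leq1\big]\leq C\,\Eb\big[Y_n\,\kappa(\hx_n-y,J_n)\big],\qquad|y|\leq\Gamma.
\end{equation}
Indeed, given $\cG_1$, with probability at least $c$ there is some $m\in\{1,\dots,|\cS|\}$ such that $J_{1-m}=j_0$ and $|z_0|,\dots,|z_{1-m}|\leq C$. If in addition $|x_1-y|\leq1$, then \eqref{eq-ric} shows inductively that $d_0,\dots,d_{1-m}\leq C$. Hence $|\hx_{1-m}-y|\leq C$. Also $Q_{1-m}\geq cQ_1$, because $Q_n\geq A_nQ_{n+1}$. Summing over $m$ proves \eqref{eq-comp}.

Now apply \eqref{eq-bal} with $Y=1$ and the $1$-Lipschitz function $\Phi(x)=u(x-y)$. It shows that the right-hand side of \eqref{eq-comp} is at most $C\EE\ell_1\leq C/\Gamma$. This proves a) for $|y|\leq\Gamma$, and the bound on $\PP(|x_1|\geq\Gamma)$ extends it to all $y$.

b) Let $v_3:=\min\{\Gamma-x_3,2\Gamma\}\in(0,2\Gamma]$ and $Z:=1+|z_1|+|z_2|$. From $x_2\leq\max\{w_2,-\Gamma\}+1$ we get
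\begin{equation}\label{eq-d1}
d_1\leq Z-v_3.
\end{equation}
For $\beta\in\{1,2\}$ let $\theta_\beta(d):=\sup_{s\leq d}(1+|s|)^\beta/(1+e^{-s})$. For integers $k\geq0$ we have $\theta_\beta(Z-k)\leq CZ^\beta$, and $\theta_\beta(Z-k)\leq Ce^{-k/4}$ if $k>2Z$. Thus
\begin{equation}\label{eq-sum}
\sum_{k\geq0}(1+k)^{2-\beta}\theta_\beta(Z-k)\leq CZ^3.
\end{equation}
By a), $\PP(k\leq v_3<k+1)\leq C/\Gamma$. Conditioning on $\cG_3$ we conclude that
$$\EE[(1-A_1)(1+|d_1|)^2]\leq\EE\theta_2(Z-v_3)\leq C\,\EE[Z^3]/\Gamma.$$
The expansion of $\EE\ell_n$ now follows from \eqref{eq-quad} and \eqref{eq-elem}.

c) Stationarity gives $\EE\Delta_0=\EE\Delta_1$. Equation \eqref{eq-bal} with $Y=P$ and $\Phi(x)=x$ reads
$$\Eb\big[\Delta_n(\Gamma+d_n+e_ng(J_n))\big]=\Eb[e_nP_n\ell_n].$$
Since $\Delta_n\leq1-A_n$, part b) yields
\begin{equation}\label{eq-flux}
\EE\Delta_n\leq C/\Gamma^2.
\end{equation}
Next we bound
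$$V:=\max_{0\leq k\leq2\Gamma}\ \frac{\EE[Q_3;\,k\leq v_3<k+1]}{1+k},$$
where $k$ runs through the integers. Take $Y=Q$ and $\Phi(x)=u(x-\Gamma+k)-k$ in \eqref{eq-bal}. This function is increasing and $1$-Lipschitz, and $-k\leq\Phi(x)\leq1+(x-\Gamma)^+$. For even $n$ we have $\hx_n\geq\hw_n$ and $Q_n=Q_{n+1}+\Delta_n$, so
$$Q_{n+1}\Phi(\hw_n)-Q_n\Phi(\hx_n)\leq k\Delta_n.$$
For odd $n$ we have $Q_n=A_nQ_{n+1}=Q_{n+1}-\Delta_n$, so by \eqref{eq-elem}
$$Q_{n+1}\Phi(\hw_n)-Q_n\Phi(\hx_n)\leq\Delta_n\Phi(\hw_n)+A_n\ell_nQ_{n+1}\leq\Delta_n(C+d_n^+).$$
We combine this with \eqref{eq-flux} and with \eqref{eq-comp} for $y=\Gamma-k$. The event $\{x_3\leq-\Gamma\}$ matters only for $k=\lfloor2\Gamma\rfloor$ and is covered by a). The result is
\begin{equation}\label{eq-V}
V\leq C\Gamma^{-2}+C\,\EE[\Delta_1d_1^+].
\end{equation}

To close this estimate, note that $d_1^+\leq|z_1|+(x_2-\Gamma)^+$ and $\Delta_2\leq\eta M_2=e^{-\Gamma-x_2}$. As $\Delta_2$ is $\cG_2$-measurable, we get $\EE[\Delta_2(1+d_1^+)]\leq C\EE\Delta_2+e^{-2\Gamma}\leq C\Gamma^{-2}$. Let $\theta$ be non-decreasing with $0\leq\theta(d)\leq1+d^+$. Then $Q_2=Q_3+\Delta_2$ and \eqref{eq-d1} imply
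\begin{equation}\label{eq-theta}
\EE[Q_2\theta(d_1)]\leq C\Gamma^{-2}+CV\,\EE\sum_{k\geq0}(1+k)\theta(Z-k).
\end{equation}
Choosing $\theta(d)=(d-R)^+$ with $R\geq1$, we obtain
$$\EE[\Delta_1d_1^+]\leq R\,\EE\Delta_1+\EE[Q_2(d_1-R)^+]\leq CR\,\Gamma^{-2}+CV\,\EE[Z^3;Z>R],$$
where $C$ does not depend on $R$. For a sufficiently large fixed $R$, the last term can be absorbed into the left-hand side of \eqref{eq-V}. Hence $V\leq C\Gamma^{-2}$. Finally $\Delta_1(1+|d_1|)\leq Q_2\theta_1(d_1)$, so c) follows from \eqref{eq-theta} and \eqref{eq-sum}.
\end{proof}

The next lemma shows that the energy $e^{-\Gamma}$ is associated with distances of order $\Gamma^2$.

\begin{lem}\label{lem-loc}
\begin{itemize}
\item[a)] For all $n\geq1$ we have $\EE e^{-\xi_n}\leq Ce^{-cn/\Gamma^2}$ and $\EE[1-e^{-\xi_n}]\leq C(\sqrt n/\Gamma)^{1/2}$.
\item[b)] Let $U(\Gamma):=(x_1/\Gamma,P_1)$ and $n:=2\lceil\Gamma^2\log^2\Gamma\rceil$. Up to errors that tend to zero in probability as $\Gamma\to\infty$, the vector $U(\Gamma)$ is a function of $t_1,\dots,t_n$, and $U(\Gamma_*)$ is a function of $(t_k)_{k>2n}$. The latter holds uniformly in $\Gamma_*\geq\Gamma\log^2\Gamma$.
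\end{itemize}
\end{lem}

\begin{proof}
a) Call a block $\{i,\dots,i+m\}$ good if
$$|z_i+\dots+z_{i+m-1}|\geq2\Gamma+3+|z_i|+|z_{i+m}|.$$
By Lemma \ref{lem-rre} a), a good block satisfies $\ell_i+\dots+\ell_{i+m-1}\geq1$. Let $m=\lceil C_0\Gamma^2\rceil$ with $C_0$ large. By the central limit theorem, applied for each initial state of the modulator, the block is good with conditional probability at least $\frac12$ given $\cG_{i+m+1}$. Dividing $\{1,\dots,n\}$ into disjoint blocks gives the first bound.

For the second bound we may assume that $\sqrt n/\Gamma$ is small. Put $R:=(\Gamma\sqrt n)^{1/2}$, so that $ne^{1-R}\leq Cn/R^2\leq1$. Suppose that $|x_{n+1}|\leq\Gamma-2R$ and $\max_{1\leq k\leq n}|z_k+\dots+z_n|\leq R$. Backward induction in \eqref{eq-ric} then shows that $\ell_k\leq e^{1-R}$ for $1\leq k\leq n$, and hence $\xi_n\leq Cn/R^2$. By Lemma \ref{lem-bar} a) and Doob's inequality, the supposition fails with probability at most $CR/\Gamma+Cn/R^2$. This proves the claim.

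b) Let $(x_k^\circ,P_k^\circ)_{k\leq n}$ solve \eqref{eq-ric} and \eqref{eq-rre} with $x_n^\circ=P_n^\circ=0$, and let $A_k^\circ$ be the corresponding coefficients. Along any solution of \eqref{eq-ric} we have $\partial x_k/\partial x_{k+1}=A_k$. The estimate for good blocks inside $\{1,\dots,n-1\}$ uses only \eqref{eq-M} and $M_n\leq1/\eta$, so it holds for all terminal values between $0$ and $x_n$. Thus
$$|x_k-x_k^\circ|\leq|x_n|e^{-N},\qquad k\leq n/2,$$
where $N$ counts the good blocks in a division of $\{n/2,\dots,n-1\}$. Moreover $|A_k-A_k^\circ|\leq|x_{k+1}-x^\circ_{k+1}|$, so \eqref{eq-rre} gives
$$|P_1-P_1^\circ|\leq n|x_n|e^{-N}+e^{-\xi_{n/2-1}}.$$
Since $\EE e^{-N}\leq Ce^{-c\log^2\Gamma}$, the first claim follows.

At the parameter $\Gamma_*$ we have $|P_1-P_{2n+1}|\leq\xi_{2n}$ and $|x_1-x_{2n+1}|\leq|z_1+\dots+z_{2n}|+\xi_{2n}$. As $\sqrt n/\Gamma_*\leq C/\log\Gamma$, the second claim follows from a) and Chebyshev's inequality.
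\end{proof}

\subsection{The joint law of the solution and its modulator}

We can now prove the main result of this section.

\begin{theorem}\label{thm-stat}
We have $\EE[P_1Q_1]\leq C/\Gamma$. Moreover, let $b:[0,1]\to[-1,1]$ be $1$-Lipschitz, let $f\in C^1(\RR)$ and $j\in\cS_0$. Then
\begin{equation}\label{eq-stat}
\bigg|\EE\big[b(P_1)f(x_1/\Gamma)\,\big|\,J_0=j\big]-\int_{-1}^1f(s)\,\frac{b(1)(1+s)+b(0)(1-s)}4\,ds\bigg|\leq C\big(\|f\|_\infty+\|f'\|_\infty\big)\frac{\log\Gamma}\Gamma.
\end{equation}
\end{theorem}

\begin{remark}
In the limit, $x_1/\Gamma$ is uniform on $[-1,1]$ and $P_1$ takes only the values $0$ and $1$. Given $x_1/\Gamma=s$, the value $1$ has probability $\frac{1+s}2$. This is what \eqref{eq-expf} suggests: the exponential functional records which barrier the time-reversed modulator meets first.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm-stat}]
Assume that $\|f\|_\infty+\|f'\|_\infty\leq1$, and let $\varphi$ solve $\varphi''=f$ with $\varphi(\pm1)=0$. We apply \eqref{eq-bal} to $Y_n=b(P_n)$ and
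$$\Phi(x,j)=\varphi(x/\Gamma)+\Gamma^{-2}\,\widetilde g(j)f(x/\Gamma).$$
By Taylor's formula, (C2) and the choice of $\widetilde g$,
$$\cA\Phi(\hx_n,J_n)=\frac{\sigma^2}{2\Gamma^2}f(x_n/\Gamma)+O(\Gamma^{-3}).$$
We write the expression on the right of \eqref{eq-bal} as
$$(Y_{n+1}-Y_n)\Phi(\hx_n,J_n)+Y_{n+1}\big(\Phi(\hw_n,J_n)-\Phi(\hx_n,J_n)\big).$$
As $\varphi(e_n)=0$, by \eqref{eq-elem} the modulus of the first term is at most
$$C\Delta_n\big((1+|d_n|)\Gamma^{-1}+(1+|d_n|)^2\Gamma^{-2}\big).$$
The second term equals $Y_{n+1}e_n\varphi'(e_n)\ell_n/\Gamma+O(\ell_n(1+|d_n|)\Gamma^{-2})$. Here $Y_{n+1}$ may be replaced by $b(\one_{\{n\ \rm odd\}})$ at the cost of $C\Delta_n(1+|d_n|)/\Gamma$, again by \eqref{eq-elem}. By Lemma \ref{lem-bar} b) and c), all these errors have mean $O(\Gamma^{-3})$. Inserting the expansion of $\EE\ell_n$, we find for $U_n:=b(P_n)f(x_n/\Gamma)$ that
\begin{equation}\label{eq-avg}
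\Eb[U_n]=\tfrac12\big(b(1)\varphi'(1)-b(0)\varphi'(-1)\big)+O(1/\Gamma).
\end{equation}
Integration by parts gives $\pm\varphi'(\pm1)=\frac12\int_{-1}^1(1\pm s)f(s)\,ds$. So the main term is the integral in \eqref{eq-stat}. The choice $b(p)=p(1-p)$ and $f=1$ gives $\EE[P_1Q_1]\leq C/\Gamma$.

It remains to condition on $J_0$. By \eqref{eq-ric} and Lemma \ref{lem-bar} we have $\EE|U_n-U_{n+1}|\leq C/\Gamma$. Since $U_n$ is $\cG_n$-measurable, (C1) gives $|\EE[U_n|J_0=j]-\EE U_n|\leq Ce^{-cn}$ for $n\geq1$. Hence
$$\big|\EE[U_1|J_0=j]-\Eb[U_n]\big|\leq Cn/\Gamma+Ce^{-cn},$$
and we take $n$ to be a large multiple of $\log\Gamma$.
\end{proof}

\section{The Refael--Moore law}\label{S4}

\subsection{The contribution of a single bond}

Let $L$ be large, and let $\Lambda$ be the power of two in $(\frac12\sqrt L,\sqrt L]$. We compare
$$X_L^-:=\one_{\{n\leq0\}}\Sigma\one_{I_L}\qquad\text{with}\qquad T_L:=\int_{\Gamma_0}^\Lambda F(a)r^2\,d\Gamma.$$
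Since $a'=2r$ and $\int F=2$, a long passage of $a$ through zero with slope $\pm2$ contributes almost exactly one to $T_L$. These passages play the role of the singlets that cross the bond.

We will use the following estimate repeatedly. Let $H\geq0$ be even and non-increasing on $[0,\infty)$. Let $\Xi\geq0$ be a function of $(t_n)_{n\geq1}$, or a function of $(t_n)_{n\leq-1}$. Given $J_0$, these two families and $t_0$ are independent. Applying Lemma \ref{lem-bar} a) to the side on which $\Xi$ does not depend, we get
\begin{equation}\label{eq-dec}
\EE\big[H(a(\Gamma))\,\Xi\big]\leq\frac C\Gamma\Big(H(0)+\int_\RR H\Big)\EE\Xi,\qquad\Gamma\geq\Gamma_0.
\end{equation}
By linearity this extends to sums of two such variables, for example to $\omega$. Note also that $\EE\omega\leq C\Gamma^{-1/2}$ by Theorem \ref{thm-stat}.

\begin{lem}\label{lem-norms}
We have $\EE\big[\|X_L^-\|_1-\|X_L^-\|_2^2\big]\leq C$ and $\EE\big|\|X_L^-\|_2^2-T_L\big|\leq C$.
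\end{lem}

\begin{proof}
Let $\widetilde X:=\int_{\Gamma_0}^\Lambda F(a)K\,d\Gamma$. By Lemma \ref{lem-rre} b),
$$\|K\one_{\{n>L\}}\|_1\leq e^{-\xi_L/2},\qquad\|K\one_{I_L}\|_1\leq(1-e^{-\xi_L})^{1/2}.$$
For $\Gamma\leq\Gamma_0$ we use $F(a)\leq\min\{1,t_0e^\Gamma\}$, which follows from $x_\pm<\Gamma$. Proposition \ref{prop-rep} a), estimate \eqref{eq-dec} and Lemma \ref{lem-loc} a) now give
$$\EE\|X_L^--\widetilde X\|_1\leq C+C\int_{\Gamma_0}^\Lambda e^{-cL/\Gamma^2}\frac{d\Gamma}\Gamma+C\int_\Lambda^\infty\Big(\frac{\sqrt L}\Gamma\Big)^{1/4}\frac{d\Gamma}\Gamma\leq C.$$
Both operators are contractions, so $|\|X_L^-\|_2^2-\|\widetilde X\|_2^2|\leq2\|X_L^--\widetilde X\|_1$. It thus suffices to prove the lemma for $\widetilde X$. By Proposition \ref{prop-rep} b),
\begin{equation}\label{eq-upper}
\|\widetilde X\|_2^2\leq\|\widetilde X\|_1\leq T_L+3\int_{\Gamma_0}^\infty F(a)\omega\,d\Gamma,
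\end{equation}
and the last integral has finite mean by \eqref{eq-dec}. Both claims will therefore follow from
\begin{equation}\label{eq-lower}
\EE\|\widetilde X\|_2^2\geq\EE T_L-C.
\end{equation}

For $2\Gamma_0\leq\Gamma\leq\Lambda/2$ let $\tau:=4\log\Gamma\leq\Gamma/2$ and
$$\Theta(\Gamma):=\int_{-\tau}^\tau F(a(\Gamma+s))\,\langle K(\Gamma),K(\Gamma+s)\rangle\,ds,\qquad\Omega(\Gamma):=\omega(\Gamma)+\int_{-\tau}^\tau\omega(\Gamma+s)\,ds.$$
All products $\langle K(\Gamma_1),K(\Gamma_2)\rangle$ are non-negative, so
$$\|\widetilde X\|_2^2\geq\int_{2\Gamma_0}^{\Lambda/2}F(a)\Theta\,d\Gamma.$$
Let $\rho\in\{-1,0,1\}$ be closest to $r(\Gamma)$. For $|s|\leq\tau$, Proposition \ref{prop-rep} b) and c) show that
$$\langle K(\Gamma),K(\Gamma+s)\rangle\geq\rho^2-C\Omega(\Gamma),\qquad|a(\Gamma+s)-a(\Gamma)-2\rho s|\leq C\tau\Omega(\Gamma).$$
As $F$ is bounded and Lipschitz, it follows that
$$\Theta\geq\rho^2\int_{-\tau}^\tau F(a+2s)\,ds-C\tau^2\Omega.$$
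If $|a|\leq\tau$, the integral is at least $1-Ce^{-\tau/2}$. If $|a|>\tau$, then $F(a)\leq e^{-\tau/2}$. In both cases
$$F(a)\Theta\geq F(a)r^2-C\tau^2F(a)\Omega-C\Gamma^{-2}.$$
By \eqref{eq-dec}, $\EE[\tau^2F(a)\Omega]\leq C\tau^3\Gamma^{-3/2}$, which is integrable. The omitted ranges $[\Gamma_0,2\Gamma_0]$ and $[\Lambda/2,\Lambda]$ contribute at most $C$ to $\EE T_L$, because $\EE F(a)\leq C/\Gamma$. This proves \eqref{eq-lower}.
\end{proof}

\begin{Prop}\label{prop-T}
We have $\EE T_L=\frac16\log L+O(1)$ and $\EE|T_L-\EE T_L|=o(\log L)$.
\end{Prop}

\begin{proof}
We first show that $F$ may be spread out. Let $G\geq\Gamma_0$, $1\leq W\leq G$ and $F_W(x):=W^{-1}F(x/W)$. The function $H(x):=\int_{-\infty}^x(F-F_W)$ satisfies $|H(x)|\leq Ce^{-|x|/(2W)}$. Since $a'=2r$, integration by parts gives
$$\int_G^{2G}(F-F_W)(a)\,r^2\,d\Gamma=\frac12\Big[H(a)r\Big]_G^{2G}-\frac12\int_G^{2G}H(a)r'\,d\Gamma.$$
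By \eqref{eq-dec} we have $\EE|H(a)|\leq CW/\Gamma$. Using also $|r'|\leq2(p_+q_++p_-q_-)$ and Theorem \ref{thm-stat}, we have $\EE|H(a)r'|\leq CW/\Gamma^2$. Thus
\begin{equation}\label{eq-smooth}
\EE\bigg|\int_G^{2G}(F-F_W)(a)\,r^2\,d\Gamma\bigg|\leq\frac{CW}G.
\end{equation}

To compute the mean we take $W=\sqrt G$ and $\Gamma\in[G,2G]$. Let $\mu_\pm(dx):=\EE[p_\pm;\,x_\pm\in dx\,|\,J_0]$. By conditional independence,
$$\EE[F_W(a)p_+p_-\,|\,J_0,t_0]=\iint F_W(x+y+2\log t_0)\,\mu_+(dx)\,\mu_-(dy).$$
Let $\mu$ have the density $(1+x/\Gamma)/(4\Gamma)$ on $[-\Gamma,\Gamma]$. Each $\nu\in\{\mu_+,\mu_-,\mu\}$ gives mass at most $C/\Gamma$ to intervals of length one. As $|F'|\leq F$, the function
$$f(s):=\int F_W(\Gamma s+y+2\log t_0)\,\nu(dy)$$
satisfies $\|f\|_\infty\leq C/\Gamma$ and $\|f'\|_\infty\leq C/W$. By \eqref{eq-stat} with $b(p)=p$, we may therefore replace first $\mu_+$ and then $\mu_-$ by $\mu$, with a total error $O(\Gamma^{-3/2}\log\Gamma)$. The density of $\mu*\mu$ has Lipschitz constant at most $C\Gamma^{-2}$, and its value at zero is
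$$\frac1{16\Gamma}\int_{-1}^1(1+s)(1-s)\,ds=\frac1{12\Gamma}.$$
Since $\int F_W=2$, $\int|x|F_W(x)\,dx\leq CW$ and $\EE|\log t_0|<\infty$, we obtain
$$\EE[F_W(a)p_+p_-]=\frac1{6\Gamma}+O(\Gamma^{-3/2}\log\Gamma).$$
The same holds for $q_+q_-$, with $b(p)=1-p$. The last two terms in \eqref{eq-r2} contribute $O(\Gamma^{-2})$ by \eqref{eq-dec}. Hence
$$\EE[F_W(a)r^2]=\frac1{3\Gamma}+O(\Gamma^{-3/2}\log\Gamma).$$
We integrate, use \eqref{eq-smooth} and sum over the powers of two $G\in[\Gamma_0,\Lambda)$. The errors are summable, and so $\EE T_L=\frac13\log\Lambda+O(1)=\frac16\log L+O(1)$.

For the second claim fix $\varepsilon\in(0,1)$. For $\Gamma\in[G,2G)$ with $G$ a power of two set $\Psi(\Gamma):=\Gamma F_{\varepsilon G}(a)r^2$. Estimate \eqref{eq-smooth} applies with $W=\varepsilon G$ as soon as $G\geq1/\varepsilon$, so
\begin{equation}\label{eq-eps}
\EE\bigg|T_L-\int_{\Gamma_0}^\Lambda\Psi(\Gamma)\frac{d\Gamma}\Gamma\bigg|\leq C\varepsilon\log L+C_\varepsilon.
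\end{equation}
The variable $\Psi(\Gamma)$ is a bounded Lipschitz function of $x_\pm/\Gamma$, $p_\pm$ and $(\log t_0)/\Gamma$, with bounds that depend only on $\varepsilon$. Let $n$ and $\Gamma_*$ be as in Lemma \ref{lem-loc} b). Up to errors that vanish in probability, $\Psi(\Gamma)$ is then a bounded function of $(t_k)_{|k|\leq n}$, and $\Psi(\Gamma_*)$ is a bounded function of $(t_k)_{|k|>2n}$. By (C1), the covariance of two such functions is at most $C_\varepsilon e^{-cn}$. Therefore
$$\sup_{\Gamma_*\geq\Gamma\log^2\Gamma}|\Cov(\Psi(\Gamma),\Psi(\Gamma_*))|\to0\quad\text{as }\Gamma\to\infty.$$
The pairs in $[\Gamma_0,\Lambda]^2$ with $\Gamma\leq\Gamma_*\leq\Gamma\log^2\Gamma$ have mass $O(\log L\,\log\log L)$ under $d\Gamma\,d\Gamma_*/(\Gamma\Gamma_*)$. So the integral in \eqref{eq-eps} has variance $o(\log^2L)$. Hence $\limsup_{L}\EE|T_L-\EE T_L|/\log L\leq C\varepsilon$, and $\varepsilon$ was arbitrary.
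\end{proof}

\subsection{The entropy of a block}

Our main theorem now follows by combining the two ends of the block.

\begin{theorem}\label{thm-main}
Let $(t_n)_{n\in\ZZ}$ be a critical Markov-modulated sequence and let $\alpha\in[\frac12,\infty)$. Then the following holds as $L\to\infty$.
\begin{itemize}
\item[a)] $\displaystyle\EE S_\alpha(L)=\frac{\log2}3\log L+O(1)$ and $\displaystyle\EE S^{\rm Is}_\alpha(L)=\frac{\log2}6\log L+O(1)$.
\item[b)] $\displaystyle\frac{S_\alpha(L)}{\log L}\to\frac{\log2}3$ and $\displaystyle\frac{S^{\rm Is}_\alpha(L)}{\log L}\to\frac{\log2}6$ in $L^1(\PP)$.
\item[c)] $\EE\sum_ks_k(1-s_k)=O(1)$. Moreover, the number $N_L$ of singular values $s_k>\frac12$ satisfies $\EE|S_\alpha(L)-N_L\log2|=O(1)$.
\end{itemize}
\end{theorem}

We comment on the statement before giving the proof.

\begin{remarks}
\begin{enumerate}
\item Part c) is a quantitative form of the random singlet picture. Up to an error with bounded mean, every fermionic mode of the block is either not entangled or maximally entangled with the rest of the chain. In particular the R\'enyi entropies have the same leading term, as predicted in \cite{FCM}.
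\item In the ground state of the XX chain, the block magnetization $\frac12\sum_{n\in I_L}\sigma_n^z$ has quantum variance $\frac14\|X_L\|_2^2$. By \eqref{eq-final} below, its mean is $\frac1{12}\log L+O(1)$. This is an integrated form of the universal correlation amplitude predicted in \cite{HVLM}.
\item The rate $d\Gamma/(3\Gamma)$ in the proof of Proposition \ref{prop-T} is the one found by renormalization in \cite{RM}. The same rate governs the sign changes of the localization point of Sinai's diffusion, see \cite{Ch}. Our derivation uses neither result.
\item Condition (C3) cannot be dropped, since constant couplings give $S_1(L)\sim\frac13\log L$, cf.\ \cite{JK}. We do not prove that the bounded remainder in a) converges. The prediction in \cite{RM} also extends to the Heisenberg chain, which is not a free fermion system and is not covered here.
\end{enumerate}
\end{remarks}

\begin{proof}[Proof of Theorem \ref{thm-main}]
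Write $X_L=X_L^-+X_L^+$ with $X_L^+:=\one_{\{n>L\}}\Sigma\one_{I_L}$. Then
$$\|X_L\|_2^2=\|X_L^-\|_2^2+\|X_L^+\|_2^2,\qquad\|X_L\|_1\leq\|X_L^-\|_1+\|X_L^+\|_1.$$
The reflection $n\mapsto L+1-n$ turns $X_L^+$ into the operator $X_L^-$ of the sequence $(t_{L-n})_{n\in\ZZ}$. This is again a critical Markov-modulated sequence, and its law depends only on the parity of $L$. So Lemma \ref{lem-norms} and Proposition \ref{prop-T} apply to both summands. They give
\begin{equation}\label{eq-final}
\begin{gathered}
\EE\big[\|X_L\|_1-\|X_L\|_2^2\big]\leq C,\qquad\EE\|X_L\|_2^2=\tfrac13\log L+O(1),\\
\EE\big|\|X_L\|_2^2-\tfrac13\log L\big|=o(\log L).
\end{gathered}
\end{equation}
By Lemma \ref{lem-ent}, this proves a) and b) for the XX chain, and \eqref{eq-Is} transfers them to the Ising chain. The first bound in \eqref{eq-final} is the first claim in c). The second claim follows from Lemma \ref{lem-ent} and the inequality $|s^2-\one_{\{s>1/2\}}|\leq3s(1-s)$ for $s\in[0,1]$.
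\end{proof}

\end{document}
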